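\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\smi}{\smallsetminus}

\begin{document}

\title[The open immersion problem for complex manifolds]{Filling of holes and the open immersion problem for complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge 2$ we construct a smooth closed hypersurface of a bounded domain of $\C^{n+1}$ which is not biholomorphic to an open subset of any Stein space. This gives a negative answer to the open immersion problem for manifolds, in every dimension where one is possible. The examples are increasing unions of Stein manifolds, and for $n=2$ the canonical bundle can be taken trivial. The proofs rest on an extension theorem for holomorphic functions.
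\end{abstract}

\maketitle

\section{Introduction.}

Let $X$ be a complex space with countable topology and let $\cO(X)$ be its algebra of holomorphic functions. The space $X$ is {\it Stein} when the following three conditions hold:
\begin{itemize}
\item[a)] $\cO(X)$ separates the points of $X$;
\item[b)] $\cO(X)$ provides local coordinates at every point of $X$;
\item[c)] the $\cO(X)$-hull of every compact subset is compact.
\end{itemize}
Conditions a) and b) pass to open subsets. The {\it open immersion problem} asks for the converse: is a space satisfying a) and b) biholomorphic to an open subset of some Stein space $Y$? The space $Y$ may be singular, the functions of $X$ need not extend to $Y$, and $Y\smi X$ need not be analytic.

The answer is positive for Riemann surfaces. It is also positive for unramified domains over a Stein manifold, thanks to the envelope of holomorphy \cite{DG}. Hence it is positive for any connected manifold once the zero set of a suitable Jacobian has been removed. Col\c toiu and Joi\c ta \cite{CJ} found a singular counterexample, and the case of manifolds remained open (see \cite{C}, \cite{P}). A natural candidate, singled out in \cite[Problem 7]{C}, was the fibre bundle of C{\oe}ur\'e and L{\oe}b \cite{CL}. It was recently ruled out by Preda \cite{P}, who realized it as an open subset of a Stein space (see also \cite[Section 6]{KO}).

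In this paper we solve the problem for manifolds. We use the idea of filling a hole, as Saracco and Tomassini \cite{ST} do for a semi $1$-corona. They use the Mayer-Vietoris sequence to write a section as a difference of two sections, one of which is already defined on the hole, and they dispose of the other by a theorem of Hartogs type. The extension of further analytic objects is then reduced to that of functions. Our argument has a similar shape, for a domain $W^*\subset\C^2$ whose hole is a complex curve. The theorems of \cite{ST} require depth at least $3$ and do not apply here; the Hartogs argument is supplied instead by a sequence of analytic discs attached to $W^*$. It follows that a Stein space containing $W^*$ and the discs has to fill the hole, and we show that it has no way of doing so.

We first prove the extension theorem for functions (Theorem~\ref{ext}) and derive from it the extension of maps and of bivector fields (Corollaries~\ref{maps} and~\ref{biv}). As an application we obtain, for every $n\ge2$, a bounded smooth hypersurface in $\C^{n+1}$ which is an increasing union of Stein open subsets and has no locally biholomorphic map to a Stein space (Theorem~\ref{main1}). Its anticanonical bundle is not generated by global sections, so one could hope to repair the problem by adding the global generation of the tensor bundles to a) and b). This fails as well: for $n=2$ there is a counterexample with the same geometric properties whose canonical bundle is trivial and all of whose tensor bundles are globally generated (Theorem~\ref{main2}).

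Some of the ingredients are classical. Gluing copies of $\C^2$ over the punctured line is Danielewski's construction (see \cite{Fi}), and gluings which preserve $dx\wedge dy/xy$ are familiar from cluster varieties \cite{GHK}. Discs which leave every compact set while their boundaries do not are the mechanism behind Forn{\ae}ss's non-Stein unions of Stein manifolds \cite{F}. The last section uses Mumford's intersection theory on normal surfaces \cite{M}.

Two questions are left untouched. We obtain examples with trivial canonical bundle only in dimension two. Moreover, every relatively compact open subset of our examples is open in a Stein manifold, and we do not know whether a relatively compact open subset of a manifold satisfying a) and b) is always open in a Stein space.

\section{Extension of functions and of bivector fields.}

\subsection{The surfaces $S$ and $S^*$}

Let $U_0=\C^*\times\C$, with coordinates $(x,y)$. For $j\ge1$ let $U_j$ be a copy of $\C^2$, with coordinates $(x,t_j)$. We identify the open subset $\{x\ne0\}$ of $U_j$ with $U_0$ by means of
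\begin{equation}\label{glue}
y=x^j(1+xt_j),
\end{equation}
and call $S$ the resulting connected surface. As a set, $S$ is the disjoint union of $U_0$ and of the lines $E_j=\{x=0\}\subset U_j$. The functions $x$ and $y$ are holomorphic on $S$ and vanish on every $E_j$. Since $x$ is a coordinate of each chart, a holomorphic function which vanishes on all the lines is divisible by $x$.

Define recursively
$$
e_k=\frac{y}{x^k}\prod_{1\le i<k}(1-e_i)^k,\qquad g_k=e_k^{k+1}\,\frac{y-x^k}{x^{k+1}}\qquad(k\ge1).
$$

\begin{lemma}\label{functions}
The functions $e_k$ and $g_k$ are holomorphic on $S$ and vanish on $E_j$ for $j\ne k$. Moreover $e_k=1$ on $E_k$, and $g_k=e_k^{k+1}t_k$ on $U_k$.
\end{lemma}

\begin{proof}
We prove the assertions on $e_k$ by induction on $k$. On $U_j$ we have $y/x^k=x^{j-k}(1+xt_j)$. If $j>k$, this is holomorphic and vanishes on $E_j$, and so does $e_k$. If $j=k$, it equals $1$ on $E_k$, as do all the factors $1-e_i$. If $j<k$, the factor $(1-e_j)^k$ is divisible by $x^k$ on $U_j$, so that $e_k$ is divisible by $x^j$ there.

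The formula for $g_k$ on $U_k$ is a restatement of (\ref{glue}). On $U_j$, $j\ne k$, the quotient $e_k/x$ is holomorphic and $y-x^k$ vanishes on $E_j$. Hence $g_k$ is holomorphic there and vanishes on $E_j$.
\end{proof}

The functions $x,y,e_k,g_k$ therefore separate the points of $S$, and in particular $S$ is Hausdorff. The pair $(x,y)$ gives local coordinates on $U_0$, and the pair $(x,g_k)$ gives local coordinates at the points of $E_k$.

\begin{lemma}\label{seq}
Let $(p_\nu)$ be a sequence in $S$ on which every function of $\cO(S)$ is bounded, and assume that $x(p_\nu)\to0$. After passing to a subsequence, either $(p_\nu)$ converges in $S$, or $e_k(p_\nu)\to0$ and $g_k(p_\nu)\to0$ for every $k$.
\end{lemma}

\begin{proof}
The functions $e_k(1-e_k)$ and $(1-e_k)g_k$ vanish on all the lines. They are thus divisible by $x$, and tend to $0$ along the sequence. By a diagonal argument we may assume that, for every $k$, $e_k(p_\nu)$ tends to $0$ or to $1$. If all these limits are $0$, then $g_k(p_\nu)\to0$ for every $k$.

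Suppose that $e_k(p_\nu)\to1$ for some $k$. Since $\{e_k\ne0\}\subset U_k$, the points $p_\nu$ eventually lie in $U_k$, and their coordinate $t_k=g_k/e_k^{k+1}$ is bounded. So a subsequence converges in $U_k$.
\end{proof}

\begin{proposition}\label{stein}
The surface $S$ satisfies {\rm a)} and {\rm b)}, and it is the increasing union of the Stein open subsets $S_N=U_0\cup\dots\cup U_N$, $N\ge1$.
\end{proposition}

\begin{proof}
It remains to prove that $S_N$ satisfies c). It is enough to show that a sequence $(p_\nu)$ on which all functions of $\cO(S_N)$ are bounded has a limit point in $S_N$. If $x(p_\nu)$ does not tend to $0$, there is one in $U_0$, because $x$ and $y$ are bounded. Otherwise we use the function $(1-e_1-\dots-e_N)/x\in\cO(S_N)$, which shows that $e_1+\dots+e_N\to1$ along the sequence. By Lemma~\ref{seq} there is a limit point in $S$. At this point $x=0$ and $e_1+\dots+e_N=1$, so it lies in $E_1\cup\dots\cup E_N$.
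\end{proof}

Now let $D=\{y=0\}\subset U_0$. Its equation in $U_j$ is $1+xt_j=0$, so $D$ is a closed curve of $S$. We put $S^*=S\smi D$. By (\ref{glue}),
\begin{equation}\label{omega}
\omega=\frac{dx\wedge dy}{xy}=\frac{dx\wedge dt_j}{1+xt_j}
\end{equation}
is a holomorphic $2$-form without zeros on $S^*$.

\subsection{Filling the hole}

Let $A=\{1/2<|x|<2\}$ and consider the following subsets of $S$:
$$
W=A\times\{|y|<2\},\qquad W^*=W\smi D,\qquad \Delta_j=\{|x|\le1,\ t_j=0\}\subset U_j.
$$
The closed disc $\Delta_j$ lies in $S^*$. Away from its centre it is the graph $y=x^j$, so its boundary lies on the torus $\{|x|=|y|=1\}\subset W^*$. We call an open subset of $S^*$ {\it admissible} if it contains $W^*$ and all the discs $\Delta_j$.

\begin{theorem}\label{ext}
Let $V$ be admissible and $f\in\cO(V)$. Then $f_{|W^*}$ extends holomorphically to $W$.
\end{theorem}

\begin{proof}
The open sets $W$ and $A\times(\PP^1\smi\{0\})$ cover $A\times\PP^1$ and meet in $W^*$. The corresponding Mayer-Vietoris decomposition of $f$ is given by its Laurent series on $W^*$,
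$$
f=\sum_{k\ge0}\sum_{m\in\Z}a_{m,k}x^my^k+\sum_{k<0}\sum_{m\in\Z}a_{m,k}x^my^k .
$$
The first term is holomorphic on $W$. We show that the second one is zero.

The series converges absolutely on the torus $\{|x|=|y|=1\}$, so $\sum|a_{m,k}|<\infty$. Fix $m\in\Z$ and $k<0$, and let $j>|m|$. The function $x\mapsto f(x,x^j)$ on the unit circle is the boundary value of $f_{|\Delta_j}$, so its Fourier coefficients of negative index vanish. For the index $m+kj<0$ this reads
$$
\sum_{l\in\Z}a_{m-lj,\,k+l}=0.
$$
Consequently
$$
|a_{m,k}|\le\sum_{l\ne0}|a_{m-lj,\,k+l}|\le\sum_{|m'|\ge j-|m|}\ \sum_{k'\in\Z}|a_{m',k'}|.
$$
The right-hand side tends to $0$ as $j\to\infty$, whence $a_{m,k}=0$.
\end{proof}

\subsection{Corollaries of the extension theorem.}

\subsubsection{}
By a theorem of Narasimhan \cite{N}, a reduced Stein space $Y$ of finite dimension has a proper injective holomorphic map $\iota$ into some $\C^N$. Such a map is a homeomorphism onto a closed subset.

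Let $V$ be admissible and let $\Phi:V\to Y$ be holomorphic. By Theorem~\ref{ext}, the restriction of $\iota\circ\Phi$ to $W^*$ extends to $W$, and by continuity the extension takes its values in $\iota(Y)$. So $\Phi_{|W^*}$ extends continuously to $W$. Embedding $Y$ locally in an affine space and using Riemann's removable singularity theorem, we get:

\begin{corollary}\label{maps}
Let $\Phi$ be a holomorphic map from an admissible open set to a reduced Stein space $Y$ of finite dimension. Then $\Phi_{|W^*}$ extends to a holomorphic map $W\to Y$.
\end{corollary}

\subsubsection{}
Let $\beta$ be a holomorphic bivector field on an admissible set $V$, that is, a section of $K_V^{-1}$. By (\ref{omega}), $h=\omega(\beta)$ is a holomorphic function on $V$, and
$$
\beta=h\,xy\,\frac{\partial}{\partial x}\wedge\frac{\partial}{\partial y}\qquad\text{on }W^*.
$$
Applying Theorem~\ref{ext} to $h$, we get:

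\begin{corollary}\label{biv}
Let $\beta$ be a holomorphic bivector field on an admissible open set. Then $\beta_{|W^*}$ extends holomorphically to $W$, and the extension vanishes on $D\cap W$.
\end{corollary}

\subsubsection{}
Let $Y$ be a Stein space and $q$ a point at which $Y$ is smooth of dimension $n$. The sheaf $\mathcal Hom(\Omega_Y^n,\cO_Y)$ is coherent, and it coincides with the anticanonical sheaf wherever $Y$ is smooth of dimension $n$. By Cartan's Theorem~A,
\begin{equation}\label{thmA}
\mathcal Hom(\Omega_Y^n,\cO_Y)\ \text{ has a global section which does not vanish at }q.
\end{equation}
Comparing this with Corollary~\ref{biv} we obtain the first counterexamples.

\begin{theorem}\label{etale}
Let $V$ be an open subset of $S$ containing $W$ and all the discs $\Delta_j$, and let $Z$ be a connected complex manifold, possibly a point. There is no locally biholomorphic map from $V\times Z$ to a Stein space.
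\end{theorem}

\begin{proof}
Suppose that $\Phi:V\times Z\to Y$ is such a map. Choose $p\in D\cap W$ and $z\in Z$, and apply (\ref{thmA}) with $q=\Phi(p,z)$ and $n=2+\dim Z$. Since $\Phi$ is locally biholomorphic, the section pulls back to a section of $K^{-1}_{V\times Z}$ which does not vanish at $(p,z)$. The restriction of $K^{-1}_{V\times Z}$ to $V\times\{z\}$ is isomorphic to $K_V^{-1}$. We thus find a holomorphic bivector field on $V$ which does not vanish at $p$. This contradicts Corollary~\ref{biv}, applied to the admissible set $V\smi D$.
\end{proof}

In view of Proposition~\ref{stein}, the manifolds $S\times\C^{n-2}$ already answer the open immersion problem in the negative for all $n\ge2$.

\section{Bounded hypersurfaces.}

We now look for an open subset of $S$ which is large enough for Theorem~\ref{etale} and small enough to be embedded in $\C^3$. Let $L$ be the closure of $W$, a compact subset of $U_0$, and let
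$$
\widehat L=\big\{p\in S\ :\ |\varphi(p)|\le\max_L|\varphi|\ \text{ for all }\varphi\in\cO(S)\big\}.
$$
We denote by $G$ the connected component of the interior of $\widehat L$ which contains $W$, and we put $G^*=G\smi D$. The set $G^*$ is connected too.

\begin{lemma}\label{G}
The set $G$ contains all the discs $\Delta_j$. Both $G$ and $G^*$ are increasing unions of Stein open subsets.
\end{lemma}

\begin{proof}
If $|c|<1$, the disc $\{|x|\le1,\ t_j=c\}$ has its boundary in $W$, by (\ref{glue}). By the maximum principle, $\widehat L$ contains the connected open set $\{|x|<1,\ |t_j|<1\}$. This set meets $W$, so it lies in $G$. Since also $\partial\Delta_j\subset W$, we have $\Delta_j\subset G$.

The hull $\widehat L$ is the intersection of the sets $\{|\varphi|<1\}$, where $\varphi\in\cO(S)$ and $\max_L|\varphi|<1$. In a coordinate ball its interior is therefore the interior of an intersection of pseudoconvex open sets, and so it is pseudoconvex. Pseudoconvexity is preserved by taking unions of connected components and by removing the curve $D$. Thus $G\cap S_N$ and $G^*\cap S_N$ are locally Stein in $S_N$. A locally Stein open subset of a Stein manifold is Stein \cite{DG}, and Proposition~\ref{stein} completes the proof.
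\end{proof}

\begin{lemma}\label{emb}
There is $f\in\cO(G)$ such that $F=(x,y,f)$ maps $G$ biholomorphically onto a bounded, locally closed submanifold of $\C^3$.
\end{lemma}

\begin{proof}
Choose positive numbers $c_k$ and $\varepsilon_k$ such that
$$
c_{k+1}\le\frac{c_k}{2},\qquad c_k\max_L|e_k|\le2^{-k},\qquad\varepsilon_k\max_L|g_k|\le\frac{c_k}{4}.
$$
The series
$$
f=\sum_{k\ge1}(c_ke_k+\varepsilon_kg_k)
$$
converges uniformly on $\widehat L$. Hence $f$ is bounded and continuous on $\widehat L$, and holomorphic on $G$. By Lemma~\ref{functions}, on $\widehat L\cap E_k$ we have
\begin{equation}\label{fE}
f=c_k+\varepsilon_kt_k,\qquad|f-c_k|\le c_k/4 .
\end{equation}
The closed discs of centre $c_k$ and radius $c_k/4$ are pairwise disjoint, and none of them contains $0$. Since $(x,y)$ are global coordinates on $U_0$, it follows from (\ref{fE}) that $F$ is injective on $\widehat L$ and is an immersion on $G$.

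It remains to see that $F$ is a homeomorphism of $G$ onto its image. Let $p_\nu,p\in G$ and suppose that $F(p_\nu)\to F(p)$. If $p\in U_0$, clearly $p_\nu\to p$. If $p\in E_k$, then $x(p_\nu)\to0$, and Lemma~\ref{seq} applies to every subsequence of $(p_\nu)$, because these points lie in $\widehat L$. The second alternative of that lemma would give $f(p_\nu)\to0$ along a subsequence, by uniform convergence, whereas $f(p)\ne0$ by (\ref{fE}). So every subsequence has a limit point $p'$ in the closed set $\widehat L$. Then $F(p')=F(p)$, that is $p'=p$. Hence $p_\nu\to p$.
\end{proof}

A bounded, connected, locally closed submanifold of $\C^{n+1}$ is closed in some bounded domain, and the coordinate functions show that it satisfies a) and b). Let $P$ be the unit polydisc of $\C^{n-2}$. Applying Lemmas~\ref{G} and~\ref{emb} and Theorem~\ref{etale} to $G\times P$, we arrive at our first main result.

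\begin{theorem}\label{main1}
For every $n\ge2$ there is a connected smooth closed hypersurface $X$ of a bounded domain of $\C^{n+1}$ such that:
\begin{itemize}
\item[1)] $X$ satisfies {\rm a)} and {\rm b)} and is an increasing union of Stein open subsets;
\item[2)] $X$ has no locally biholomorphic map to a Stein space. In particular, it is not biholomorphic to an open subset of a Stein space.
\end{itemize}
\end{theorem}

Neither the dimension nor the codimension can be lowered, since open Riemann surfaces are Stein and a submanifold of codimension zero is open in $\C^n$.

\section{Surfaces with trivial canonical bundle.}

The obstruction of Theorem~\ref{etale} sits on the curve $D$ and disappears when $D$ is removed. We begin with an example which shows that a Stein surface may contain $W^*$ without conflicting with Corollaries~\ref{maps} and~\ref{biv}.

\medskip
\noindent{\bf Example.} Embed the elliptic curve $C=\C^*/5^{\Z}$ as a plane cubic, and let $Y\subset\C^3$ be the affine cone over it. The blow-up of the vertex is the total space of a line bundle over $C$. The annulus $A$ embeds in $C$ and the bundle is trivial over it, so $W$ embeds in the blow-up, with $D\cap W$ inside the zero section. In this way $W^*$ becomes an open subset of $Y$, and the inclusion extends to $W$ by sending $D\cap W$ to the vertex. The canonical sheaf of $Y$ is generated by a $2$-form with a simple pole along the zero section. Hence every bivector field on $Y$ vanishes along $D\cap W$.

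\medskip
The purpose of this section is to prove that such a contraction of the hole is incompatible with the discs $\Delta_j$. We need a topological form of Mumford's theorem that two curves through a point of a normal surface have positive intersection number \cite{M}.

\begin{lemma}\label{link}
Let $q$ be a point of a normal surface $Y$, and let $H\ni q$ be a closed analytic curve of a neighbourhood of $q$. Then $q$ has arbitrarily small neighbourhoods $U$ with the following property. If $\kappa$ is a holomorphic map of a closed disc centred at $0$ into $U$, with $\kappa(0)=q$ and $\kappa^{-1}(H)=\{0\}$, then the boundary loop of $\kappa$ is not homologous to zero in $U\smi H$.
\end{lemma}

\begin{proof}
Let $\pi:\widetilde U\to U$ be a resolution of the singularity $q$, or the blow-up of $q$ if this point is smooth. The fibre $\pi^{-1}(q)$ is a connected curve. Its irreducible components $C_1,\dots,C_r$ have negative definite intersection matrix \cite{M}. We may take $U$ arbitrarily small and such that $\widetilde U$ retracts by deformation onto $\pi^{-1}(q)$.

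Let $\widetilde H$ be the strict transform of $H$. The numbers $\widetilde H\cdot C_i$ are nonnegative and not all zero. By definiteness there are an integer $N>0$ and a nonzero divisor $M=\sum m_iC_i$, with $m_i\in\Z$, such that
$$
(N\widetilde H+M)\cdot C_i=0,\qquad i=1,\dots,r.
$$
In particular $M\cdot C_i\le0$ for all $i$.

We claim that all the $m_i$ are positive. Write $M=M_+-M_-$, where $M_+$ and $M_-$ are effective and have no common component. Then
$$
0\ge M\cdot M_-=M_+\cdot M_--M_-^2\ge-M_-^2,
$$
so $M_-=0$. If some $m_i$ were zero, by connectedness there would be a component $C_i$ outside the support of $M$ which meets this support. Then $M\cdot C_i>0$, which is impossible.

A class in $H^2(\widetilde U,\Z)=H^2(\pi^{-1}(q),\Z)$ is determined by its values on the $C_i$. So the line bundle $\cO(N\widetilde H+M)$ is topologically trivial. In a continuous trivialization, its canonical section is a continuous function $s$ on $\widetilde U$ whose zero set is $\pi^{-1}(H)$. Thus $s$ gives a continuous map $U\smi H\to\C^*$.

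The map $\kappa$ lifts holomorphically to $\widetilde U$. The canonical section pulls back to a holomorphic section on the disc which vanishes at $0$ and nowhere else. By the argument principle, $s$ has positive winding number along the boundary loop of $\kappa$. This loop is therefore not homologous to zero in $U\smi H$.
\end{proof}

\begin{theorem}\label{adm}
No admissible open subset of $S^*$ is biholomorphic to an open subset of a Stein space.
\end{theorem}

\begin{proof}
Supp$\,$ose that an admissible set $V$ is open in a Stein space $Y$. The component of $V$ containing $W^*$ is still admissible, so we may assume that $V$ is connected. We replace $Y$ by the normalization of the irreducible component of $Y_{\rm red}$ which contains $V$. Then $Y$ is a normal Stein surface, its singular set is discrete, and $V$ is open in its regular part.

By Corollary~\ref{maps}, the inclusion $W^*\subset Y$ extends to a holomorphic map $\Phi:W\to Y$. Put $D_0=D\cap W=A\times\{0\}$. There are two cases.

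\smallskip
{\it Case 1: $\Phi$ is not constant on $D_0$.} Choose $p\in D_0$ such that $\Phi(p)$ is a regular point of $Y$. The fibre of $\Phi$ through $p$ meets $D_0$ in a discrete set and $W^*$ in at most one point. So $p$ is isolated in its fibre, and $\Phi$ is a finite branched covering from a neighbourhood of $p$ onto a neighbourhood of $\Phi(p)$. Its degree is one, because $\Phi$ is injective outside $D_0$. Hence $\Phi$ is biholomorphic near $p$.

Apply (\ref{thmA}) with $q=\Phi(p)$ and restrict the section to $V$. We obtain a bivector field on $V$ whose restriction to $W^*$ extends to a neighbourhood of $p$ with a nonzero value at $p$. This contradicts Corollary~\ref{biv}.

\smallskip
{\it Case 2: $\Phi(D_0)$ is a single point $q$.} As $y\to0$, the points $(1,y)$ of $W^*$ tend to $q$ in $Y$, while they have no limit in $S^*$. Since $V$ is open in $Y$, it follows that $q\notin V$.

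The map $y\mapsto\Phi(1,y)$ is thus injective on $\{|y|\le1\}$. It sends the open unit disc properly into the complement of the image of the unit circle. Its image
$$
H=\{q\}\cup\{(1,y)\ :\ 0<|y|<1\}
$$
is therefore a closed analytic curve of a neighbourhood of $q$. Observe that
\begin{equation}\label{avoid}
\text{a point of $V$ at which $x\ne1$ does not belong to $H$.}
\end{equation}
Let $U$ be given by Lemma~\ref{link}. Choose $0<\varepsilon<1$ so small that $\Phi$ maps $\{|x|=3/4,\ |y|\le\varepsilon\}$ into $U$. By (\ref{avoid}), the set
$$
R=\{|x|=3/4,\ 0<|y|\le\varepsilon\}
$$
is contained in $U\smi H$. The group $H_1(R,\Z)$ is freely generated by the circles
$$
\lambda=\{|x|=3/4,\ y=\varepsilon\},\qquad\mu=\{x=3/4,\ |y|=\varepsilon\}.
$$

Now consider the smaller discs $\Delta'_j=\{|x|\le3/4,\ t_j=0\}\subset V$. The boundary of $\Delta'_j$ is the circle $\{|x|=3/4,\ y=x^j\}$. For large $j$ it lies in $R$, where its class is $\lambda+j\mu$. As $j\to\infty$ these circles tend uniformly to $q$ in $Y$. By the maximum principle, applied to the components of Narasimhan's map $\iota:Y\to\C^N$, the whole discs $\Delta'_j$ tend uniformly to $q$. Together with (\ref{avoid}), this gives $\Delta'_j\subset U\smi H$ for all large $j$.

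Hence $\lambda+j\mu=0$ in $H_1(U\smi H,\Z)$ for all large $j$. Taking two consecutive values of $j$, we find $\mu=0$. But $\mu$ is the boundary loop of the disc $\kappa(y)=\Phi(3/4,y)$, $|y|\le\varepsilon$. This disc lies in $U$, and it satisfies $\kappa(0)=q$ and, by (\ref{avoid}), $\kappa^{-1}(H)=\{0\}$. This contradicts Lemma~\ref{link}.
\end{proof}

By Lemma~\ref{G}, the set $G^*$ is admissible. By Lemma~\ref{emb}, it is a bounded locally closed submanifold of $\C^3$, so its cotangent bundle is generated by $dx$, $dy$ and $df$. The form $\omega$ trivializes its canonical bundle and identifies its tangent bundle with its cotangent bundle. Theorem~\ref{adm} now gives our second main result.

\begin{theorem}\label{main2}
There is a connected smooth closed hypersurface $X$ of a bounded domain of $\C^3$ such that:
\begin{itemize}
\item[1)] $X$ satisfies {\rm a)} and {\rm b)} and is an increasing union of Stein open subsets;
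\item[2)] $K_X$ is trivial, and every bundle $T_X^{\otimes a}\otimes(T_X^*)^{\otimes b}$ is generated by finitely many global sections;
\item[3)] $X$ is not biholomorphic to an open subset of any Stein space.
\end{itemize}
\end{theorem}

By the adjunction formula, this hypersurface has trivial normal bundle. Nevertheless it has no equation, however small a neighbourhood one takes.

\begin{corollary}\label{eq}
Let $X\subset\C^{n+1}$ be one of the hypersurfaces of Theorems~\ref{main1} and~\ref{main2}. A holomorphic function on a connected open neighbourhood of $X$ which vanishes on $X$ is identically zero. In particular, no neighbourhood of $X$ retracts holomorphically onto $X$.
\end{corollary}

\begin{proof}
Suppose that $u\not\equiv0$ is such a function. Shrinking its domain $\Omega$, we may assume that $X$ is closed in $\Omega$. Then $X$ is an irreducible component of $\{u=0\}$. The envelope of holomorphy $\widetilde\Omega$ is a Stein manifold which contains $\Omega$ as an open subset, and $u$ extends to a function $\widetilde u$ on it \cite{DG}. The normalization $Y$ of $\{\widetilde u=0\}$ is a Stein space. Since $X$ is smooth, it is a connected component of the part of $Y$ lying over $\Omega$. So $X$ is open in $Y$, a contradiction.

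Finally, if $\rho$ were a holomorphic retraction onto $X$, the components of $\rho(z)-z$ would vanish on $X$ without being all identically zero.
\end{proof}

\end{document}
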